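# Random lattices attain Rogers' covering bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every convex body $K\subset\mathbb R^n$, a Haar–Siegel random lattice has $K$-covering density at most $(1+\delta)n\log n$, except with exponentially small probability. For the Euclidean ball the bound is $(\frac12+\delta)n\log n$. The previous bound for random lattices was of order $n^2$, and the previous existence bound was $Cn\log n$.

## 1. Introduction

Let $\mu_n$ be the Haar–Siegel probability measure on lattices of covolume one in $\mathbb R^n$. For a convex body $K$, let $\Theta_K(L)$ be the least volume of a dilate $rK$ with $L+rK=\mathbb R^n$. Put $\Theta_{n,K}=\inf_L\Theta_K(L)$.

**Previous results.** The main theorem of Ordentlich, Regev and Weiss [ORW] states that
$$\mu_n\{\Theta_K(L)>M\}\le Ce^{-cM/n^2}\qquad(Cn^2\le M\le cn^3).$$
They define $\tau$ as the infimum of those $s$ for which $\mu_n\{\Theta_K(L)<n^s\}\to1$ uniformly in $K$, and $\tau_\circ$ as the same exponent for balls. They obtain $1\le\tau_\circ\le\tau\le2$, the lower bound coming from [CFR], and ask whether the upper bound can be improved. Later work on random lattices gives nearly constant covering multiplicity at density $O(n^3)$ [ORW2] and then $O(n^2)$ [Lu].

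Better bounds are known for the existence problem. Li and Liu [LL] proved $\Theta_{n,K}\le Cn\log n(\log\log n)^{10/3+o(1)}$, and OpenAI [O1] proved $\Theta_{n,K}\le Cn\log n$ with an absolute constant $C$. Some bodies require density $cn\log n$ [LL, O2]. For coverings by arbitrary translates, Rogers [R1] proved the bound $(1+o(1))n\log n$, and Dumer [Du] proved $(\frac12+o(1))n\log n$ for balls; see also [BGLPS].

**New results.** We show that the last two bounds hold for lattices, and indeed for most lattices. The polar projection body $\Pi^*K$ is the unit ball of the norm $h\mapsto\frac12\int_{\partial K}|\langle h,\mathbf n\rangle|$, where $\mathbf n$ is the unit normal. Consider the affine invariant
$$I(K)=-\log\big(|K|^{n-1}|\Pi^*K|\big).$$
For the Euclidean ball $B$, the projection inequalities of Petty and Zhang (see [S]) give
$$\tfrac12n\log n-O(n)=I(B)\le I(K)\le n\log n .$$

**Theorem 1.** *For every $\delta>0$ there are $c>0$ and $n_0$ such that, for all $n\ge n_0$ and every convex body $K\subset\mathbb R^n$,*
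$$\mu_n\{L:\Theta_K(L)>I(K)+\delta n\log n\}\le e^{-cn}.$$

This implies the estimate of [ORW] throughout its range. It also gives the following.

**Corollary 2.**

1. *$\tau=\tau_\circ=1$.*
2. *$\Theta_{n,K}\le(1+o(1))\,n\log n$, uniformly in $K$.*
3. *$\Theta_{n,B}\le(\frac12+o(1))\,n\log n$.*

The order $n\log n$ is optimal for general bodies. We do not claim that the constants are optimal.

Let $\operatorname{unc}(J,L)$ be the density of the complement of $L+J$. The Rogers–Schmidt estimate shows that this behaves like $e^{-|J|}$ for $|J|\le cn$; see also [K2]. Our main step extends the upper bound to volumes of order $n\log n$.

**Theorem 3.** *For every $\delta>0$ there is $c>0$ such that the following holds for large $n$. If $K$ is a convex body of volume $V\in[n,2n\log n]$, then with probability at least $1-e^{-cn}$,*
$$\operatorname{unc}(K,L)\le\exp\Big(-\min\Big\{V,\frac{V+n\log n}2\Big\}+\delta n\log n\Big).$$

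**Method.** We spread out the indicator of $K$ by a heat flow, which amounts to moving the lattice points independently. Haar measure is invariant under shears, which move all the points together. As in Gaussian interpolation arguments, the difference between the two motions is a sum over pairs of points.

We control this sum by conditioning on a random sample of the points, after which two further samples are nearly independent. This is the pinning idea of Montanari [M] and Raghavendra–Tan [RT]. It needs the joint law of only $o(n)$ points. Mass that has become very diffuse is handled by the Hecke–Kakeya method of [ORW], combined with a descent step of Dhar and Dvir [DD]. The second term in the minimum comes from translates of $L$ that are nearly symmetric about the centroid of $K$.

## 2. Quoted results and conventions

A *grid* is a translate $\Lambda=L+t$. Let $\mu$ be its law when $L\sim\mu_n$ and $t$ is uniform in $\mathbb R^n/L$. Write $\Lambda(g)=\sum_{x\in\Lambda}g(x)$. Note that $\operatorname{unc}(J,L)$ is the measure of the set of $t$ with $(L+t)\cap J=\emptyset$. The *rank* of a set is one plus the dimension of its affine hull.

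We use the following results, for large $n$.

**(A)** (Siegel, Rogers [R2].) For $k\le n$ and Borel $g\ge0$, the $\mu$-expectation of the sum of $g$ over affinely independent $k$-tuples in $\Lambda$ is $\int g$. Also, $L$ has a nonzero point in a Borel set $J$ with probability at most $|J|$.

**(B)** (Rogers, Schmidt; [ORW, Theorem 2.3].) If $J$ is Borel and $|J|\le n/10$, then $|\mu\{\Lambda\cap J=\emptyset\}-e^{-|J|}|\le Ce^{-n/10}$.

**(C)** ([ORW, Corollary 2.9], based on [KLSS].) Let $p\ge n$ be prime. If a subset of $\mathbb F_p^n$ has density $b$, then it contains a translate of at most a proportion $e^2b$ of the two-dimensional subspaces.

**(D)** ([K1]; for the second inequality, combined with [EL, Theorem 1].) If $Y$ is isotropic and log-concave in dimension at most $n$, and $g$ is standard Gaussian, then for every seminorm
$$\operatorname{Var}|Y|^2\le Cn\log n,\qquad \mathbb E\|Y\|\le C(\log n)^{3/2}\,\mathbb E\|g\|.$$
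If the uniform measure on $K$ is isotropic, then $c\le\operatorname{Leb}(K)^{-1/n}\le C\sqrt{\log n}$ [K1] and $B\subset K\subset(n+1)B$ [KLS].

**(E)** (Rogers, Brascamp–Lieb–Luttinger [BLL].) For real $a_{ij}$, the volume of $\{(x_1,\dots,x_r):\sum_ja_{ij}x_j\in J\text{ for all }i\}$ does not decrease when $J$ is replaced by the centred ball of the same volume.

**(F)** (Edmonds [Ed].) Let $a$ be a positive integer. If, for every $r$, each subset of rank $r$ of a finite set has at most $ar$ points, then the set is a union of $a$ affinely independent sets.

**Standing conventions.** Fix $0<\varepsilon<10^{-4}$. Constants $c,C$ depend only on $\varepsilon$, and $n$ is large in terms of $\varepsilon$. We write $a\lesssim b$ for $a\le(\log n)^Cb$, and $\tilde O(b)$ for a quantity of absolute value $\lesssim b$. Matrix norms are Hilbert–Schmidt unless marked "op". Put
$$\kappa=\lceil n^\varepsilon\rceil,\qquad d=\kappa^{25},\qquad m=n-d,\qquad\eta=n^{-100}.$$

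Let $K$ have volume $V\in[n/2,2n\log n]$. Translate $K$ and choose the Euclidean structure so that its uniform measure is isotropic. Volumes and integrals still refer to the original measure, for which $L$ has covolume one.

Write $x=(y,z)\in\mathbb R^d\times\mathbb R^m$ and $\zeta=\zeta(x)=z/\sqrt m$. By (D),
$$|\{|y|\le n^{112},\ |\zeta|\le a\}|\le(\log n)^na^m.\tag{1}$$
Call a nonzero vector *short* if $|y|\le n^{105}$ and $|\zeta|\le\kappa^{-1/2}$. By (A) and (1), $L$ has a short vector with probability at most $e^{-n}$. Finally, let $Q=\{|y|\le n^{104},\ |z|\le n^2\}$.

## 3. Two lemmas on random lattices

Let $v^+(x)$ and $v^-(x)$ denote the maximum and minimum of $v$ on $x+n^{-11}B$.

**Lemma 4.** *Let $v:\mathbb R^n\to[0,n^{-90}]$ be continuous and supported in $Q$. With probability at least $1-e^{-cn}$, every translate $\Lambda$ of $L$ satisfies*
$$(1-\varepsilon)\int v^--\frac1n\le\Lambda(v)\le(1+\varepsilon)\int v^++\frac1n .$$

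*Proof.* Fix a prime $p\in[n^{12},2n^{12}]$.

*Step 1: one random translate.* Let $\Lambda_0$ be a random grid rescaled to covolume $p^2$. For $g\in\{v^-,v^+\}$, put $Y=p^2\Lambda_0(g)/(\int g+1/n)$ and $a=\mathbb EY\le1$. We claim that
$$\Pr(|Y-a|\ge\varepsilon/2)\le e^{-cn}.\tag{2}$$

Let $w$ be continuous, compactly supported and $[0,1]$-valued, with $p^{-2}\int w\le n/20$. Divide space into small cubes, and keep each independently with probability equal to $w$ at its centre. Apply (B) to the union of the kept cubes and let the mesh tend to zero. This gives
$$\Big|\mathbb E\prod_{x\in\Lambda_0}(1-w(x))-e^{-p^{-2}\int w}\Big|\le Ce^{-n/10}.$$
Define $Y'$ like $Y$, using a Poisson process of intensity $p^{-2}$. It follows that $|\mathbb Ee^{-jY}-\mathbb Ee^{-jY'}|\le Ce^{-n/10}$ for $0\le j\le n/20$.

Each summand of $Y'$ is at most $n^{-60}$, so Bernstein's inequality gives $\Pr(|Y'-a|>1/n)\le e^{-n}$. By the binomial theorem, for $2k\le n/20$,
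$$\mathbb E(e^{-Y}-e^{-a})^{2k}\le n^{-2k}+e^{-n}+C4^ke^{-n/10}.$$
The event in (2) implies $|e^{-Y}-e^{-a}|\ge\varepsilon/12$. Markov's inequality, with $k$ a small multiple of $n$, proves (2).

*Step 2: a rare event.* Choose $L\sim\mu_n$ and then a uniform sublattice $L_0$ with $L/L_0\cong\mathbb F_p^2$. The group $\mathrm{SL}_n(\mathbb R)$ is transitive on such pairs. By uniqueness of the invariant measure, $L_0$ is Haar random of covolume $p^2$, and given $L_0$, the plane $L/L_0$ is uniform in $p^{-1}L_0/L_0\cong\mathbb F_p^n$.

Let $\mathcal B\subset\mathbb R^n/L_0$ be the set of translations for which the event in (2) occurs for $v^-$ or $v^+$. Let $\mathcal A$ be the event that every coset of $p^{-1}L_0/L_0$ contains a translate of $L/L_0$ lying in $\mathcal B$. In some coset the density of $\mathcal B$ is at most its Haar measure. Hence (C) and (2) give $\Pr(\mathcal A)\le e^{-cn}$.

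Also $L_0+nB=\mathbb R^n$ with probability at least $1-e^{-cn}$. Indeed, (B) applied to a subset of $(n/2)B$ shows that, with this probability, that ball covers more than half of the torus. Its double then covers the whole torus.

*Step 3: descent.* Suppose that $L$ has no short vector and that the conclusion fails for $L+t$. Put $S=(L+t)(v)$. No two points of $(L+t)\cap Q$ are congruent modulo $pL$.

For a uniform homomorphism $\chi:L\to\mathbb F_p^2$, put $S_j=\sum_{\chi(x)=j}v(x+t)$. Only diagonal terms contribute to the variance, so
$$\mathbb E\sum_j(S_j-S/p^2)^2\le n^{-90}S.$$
Thus, for at least half of the sublattices $L_0$, all $p^2$ cosets satisfy $|p^2S_j-S|\le n^{-20}(1+S)$.

For such $L_0$, the definition of $v^\pm$ gives $t'+L/L_0\subset\mathcal B$ whenever $|t'-t|\le n^{-11}$. If also $L_0+nB=\mathbb R^n$, every coset of $p^{-1}L_0$ contains such a point $t'$, so $\mathcal A$ occurs. Step 2 now bounds the probability of failure. ∎

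The next lemma follows Rogers' use of rearrangement to bound moments of lattice point counts.

**Lemma 5.**

*(a) For Borel $J$ and $1\le k\le n/4$, we have $\mathbb E_\mu\,\#(\Lambda\cap J)^k\le2k\,3^{k^2}(1+|J|)^k$.*

*(b) Let $K^+$ be a convex body with $1\le|K^+|\le e^{\sqrt n}$. With probability at least $1-e^{-cn}$, for every translate $\Lambda$ of $L$, every set of at most $n\kappa^{-1/3}$ points of $\Lambda\cap K^+$ is a union of at most $\kappa^{1/3}$ affinely independent sets.*

*Proof.* A *pattern* is a tuple $\mathbf p=(p_1,\dots,p_k)$ of rank $r$ in $\mathbb Z^{r-1}$, taken up to affine automorphisms of $\mathbb Z^{r-1}$. Put $\tilde p_i=(1,p_i)$, and let $q$ be the largest absolute determinant of $r$ of these vectors.

There are at most $q^r(3^rq)^k$ patterns with given $r,k,q$. To see this, use coordinates in which a largest simplex is the standard one. The ambient lattice becomes one of at most $q^r$ superlattices of index $q$. By Cramer's rule all the points lie in $[-1,1]^{r-1}$, which contains at most $3^rq$ lattice points.

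A *copy* of $\mathbf p$ in $J$ is an injective affine map $\mathbb Z^{r-1}\to\Lambda$ sending every $p_i$ into $J$. By (A), the expected number of copies is
$$\mathcal I(\mathbf p,J)=\int_{\mathbb R^{n\times r}}\prod_i1_J(A\tilde p_i)\,dA\le q^{-n}|J|^r .$$
Every $k$-tuple in $\Lambda\cap J$ arises from a copy of some pattern. Summing over $r$ and $q$ proves (a).

For (b), put $\gamma(\mathbf p)=\det(\frac rk\sum_i\tilde p_i\tilde p_i^{\mathsf T})$. Use (E) to replace $J$ by a ball, of radius $b$ say. The integrand is then at most $\exp(\frac{nr}2-\frac{nr}{2kb^2}\sum_i|A\tilde p_i|^2)$. Integrating this Gaussian and using Stirling's formula gives
$$\mathcal I(\mathbf p,J)\le(n|J|)^r\gamma(\mathbf p)^{-n/2}.\tag{3}$$

Let $\alpha=1+\varepsilon/10$ and $a=\frac13\log(2-2^{1-\alpha})>0$. Choose a constant $r_0\ge2$ such that
$$\sum_{r\ge r_0}(10/a)^ne^{-arn/4}\le e^{-n},$$
and put $C_0=11^{r_0}$. By (F), it suffices to show that every subset of $\Lambda\cap K^+$ of rank $r\le n\kappa^{-1/3}$ has at most $C_0r^\alpha$ points.

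The Rogers–Shephard inequality gives $|K^+-K^+|\le4^n|K^+|$. So, with probability at least $1-e^{-cn}$, $L$ has no nonzero point in $\frac15(K^+-K^+)$. A packing argument in the norm with unit ball $K^+-K^+$ then bounds each set of rank $r$ by $11^r$ points. This settles $r<r_0$.

Otherwise, take a counterexample of minimal rank $r\ge r_0$ with exactly $k=\lfloor C_0r^\alpha\rfloor+1$ points. Note that $k\le n^{1-\varepsilon/5}$. Its subsets of rank $j<r$ have at most $k(j/r)^\alpha$ points. It therefore contains at least $k^r\prod_{j<r}(1-(j/r)^\alpha)$ ordered independent $r$-tuples. By Cauchy–Binet, its pattern satisfies
$$\gamma(\mathbf p)\ge\prod_{j=0}^{r-1}\frac{1-(j/r)^\alpha}{1-j/r}\ge e^{ar},\qquad\gamma(\mathbf p)\ge k^{-r}q^2 .$$
Here every factor is at least $1$, and those with $j\ge r/2$ are at least $2-2^{1-\alpha}$.

Let $J=(1+a/10)K^+$. By (3), the expected number of copies in $J$ of all such patterns is at most
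$$\sum_{q\ge1}q^r(3^rq)^k(n|J|)^r(k^rq^{-2})^{2k}e^{-ar(n/2-2k)}\le e^{-arn/4},$$
because $k\log k=o(n)$.

A copy in $K^+$ stays in $J$ under all translations from $(a/10)K^+$. So if some translate of $L$ has a copy in $K^+$, the number of copies in $J$, averaged over $t$, is at least $(a/10)^n$. Markov's inequality and the choice of $r_0$ finish the proof. ∎

## 4. Smoothing the body

### Trimming

There is a Borel set $K_0\subset K$ of volume $(1-o(1))V$ on which $\big||\zeta|-1\big|\le n^{-1/3}$, and such that
$$\int_{K_0}\exp\Big(\frac{\langle z,e\rangle^2}{4\log^6n}\Big)\le CV\qquad(|e|=1).\tag{4}$$

To construct it, first discard the points that violate the bound on $|\zeta|$. By (D) they have volume $o(V)$. Next, for each dyadic integer $j\le2n$, keep discarding sets $\{|\langle z,e\rangle|>\sqrt j\log^3n\}$ as long as one of them meets the remainder in volume greater than $e^{-j}V$.

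At most $e^j$ sets are discarded for each $j$. Apply (D) to the maximum of the corresponding functions $|\langle z,e\rangle|$. By Markov's inequality, the union of these sets has volume $O(V\log^{-3/2}n)$ in $K$. The total loss is therefore $o(V)$, and the tail bounds that hold at the end imply (4).

### Smoothing

Let $\varphi$ be the probability density proportional to $e^{-n^5|x|}$. It has mass at most $e^{-n^2/3}$ outside $n^{-3}B$. Put $U_*=(1-\varepsilon)1_{K_0}*\varphi$. For a positive definite $d\times d$ matrix $\Sigma$, define
$$U(y,z)=\mathbb E\,U_*(y+\Sigma^{1/2}g,z),\qquad J=\{U\ge\eta\},$$
where $g$ is standard Gaussian in $\mathbb R^d$. Then $0<U\le1-\varepsilon$, $\int U\le V$, and $\log U$ is $n^5$-Lipschitz.

The integral of $U_*$ along any line is at most $2(n+1)$. Consequently
$$J\ne\emptyset\ \Longrightarrow\ \|\Sigma\|_{\rm op}^{1/2}\le n^{102}.\tag{5}$$
It follows that
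$$J\subset K^+:=\{|y|\le n^{103}\}\times(1+n^{-3})\operatorname{pr}_z(K).$$
Since $K\supset(1-1/n)K+n^{-1}B$, Fubini's theorem gives $|K^+|\le Cn^{104d}V\le e^{\sqrt n}$.

The Gaussian smoothing does not change $z$. So the properties of $K_0$ and the tail of $\varphi$ give
$$\big||\zeta|-1\big|\le2n^{-1/3}\ \text{ on }J,\qquad\int_JU\exp\Big(\frac{n\langle\zeta,e\rangle^2}{\log^7n}\Big)\le CV\quad(|e|=1).\tag{6}$$

Fix a smooth convex function $\psi_0$ that vanishes on $(-\infty,1]$ and has slope one on $[2,\infty)$. Put $\psi(s)=\eta\psi_0(s/\eta)$. For $\lambda\in\{1,2\}$, define
$$W=\psi(U),\qquad u=\psi(U-3\eta),\qquad f=-\lambda^{-1}\log(1-u),\qquad F(\Lambda)=\Lambda(f).$$
Then $W\le U1_J$, $0\le U-u\le5\eta$, and $u/2\le f\le u/\varepsilon$. On the support of $f$ we have $W\ge U/2$.

Call a derivative *normalized* if it is taken in directions $(\Sigma^{1/2}e,0)$ with $|e|=1$. Gaussian integration by parts writes a normalized derivative of $U$ of order $k\le4$ as $\mathbb E[U_*(y+\Sigma^{1/2}g,z)\,q(g)]$, where $q$ is a Hermite polynomial of degree $k$. Hölder's inequality with exponent $\log n$ bounds this by $U^{1-1/\log n}(C\log n)^{k/2}$. By the chain rule,
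$$\text{on }J,\text{ normalized derivatives of }U,W,u,f\text{ of order at most }4\text{ are }\tilde O(U).\tag{7}$$
One further Euclidean derivative of $U$ costs a factor $n^5$. The proof of (7) also applies if $U_*$ is first convolved with any probability measure.

### Typical configurations

Put $X=\Lambda\cap J$. Call distinct $x,x'\in X$ *linked* if $|\langle\zeta,\zeta'\rangle|>\kappa^{-15}$, where $\zeta'=\zeta(x')$.

**Lemma 6.** *Fix $\Sigma$. After excluding a set of lattices of measure at most $e^{-cn}$ and a set of grids of measure at most $\exp(-n\kappa^{1/6})$, the following hold.*

*(a) For every $w:X\to[0,1]$, we have $\|\sum_Xw\,\zeta\zeta^{\mathsf T}\|_{\rm op}\le\kappa(1+n^{-1}\sum_Xw)$.*

*(b) All but at most $\kappa^{70}$ linked pairs have the same sum $x+x'$.*

*(c) $\sum_XU\le2F+3V$.*

*Proof.* We may assume that $L$ has no short vector and satisfies Lemma 5(b).

(a) Fix $j\le n$. By (A), (6) and a $\frac14$-net of the sphere, the expected number of affinely independent $j$-tuples in $X$ with $\|\sum\zeta\zeta^{\mathsf T}\|_{\rm op}>\kappa^{1/4}$ is at most
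$$9^n(CV/\eta)^j\exp\big(-n\kappa^{1/4}/(2\log^7n)\big)\le\exp(-n\kappa^{1/5}).$$
Exclude all grids containing such a tuple.

Any set of at most $n$ points of $X$ splits into $O(\kappa^{2/3})$ independent sets. So, for a unit vector $e$, the $n$ largest values of $\langle\zeta,e\rangle^2$ have sum at most $\kappa$. Each remaining value is at most $\kappa/n$. This proves (a).

(b) By (A) and (6), the expected number of affinely independent tuples consisting of $\kappa^{31}$ linked pairs is at most
$$\Big[(CV/\eta)^2\exp\big(-n\kappa^{-30}/(4\log^7n)\big)\Big]^{\kappa^{31}}\le\exp(-n\kappa^{1/5}).$$
Exclude these grids as well.

Take a maximal family of linked pairs whose vectors $\zeta$ are jointly linearly independent. Let $\pi$ be the orthogonal projection onto their span, which has dimension less than $2\kappa^{31}$. By (a), at most $4\kappa^{34}$ points have $|\pi\zeta|>1/\kappa$, and each point is linked to at most $3\kappa^{31}$ others. Discard the pairs that involve a point with $|\pi\zeta|>1/\kappa$.

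For every remaining linked pair, $(1-\pi)\zeta$ and $(1-\pi)\zeta'$ are parallel, by maximality. Both have length $1+O(1/\kappa)$. So one of $|\zeta-\zeta'|$ and $|\zeta+\zeta'|$ is $O(1/\kappa)$. In the first case $x-x'$ would be short, so the second case holds. Two distinct sums $x+x'$ would then differ by a short vector of $L$.

(c) Apply Lemma 4 to $(U-u)\chi$, where $\chi$ is a continuous $[0,1]$-valued cutoff, equal to one on $K^+$ and supported in $Q$. Its upper envelope is at most $2U$. Hence $\sum_X(U-u)\le3V$. Also $\sum_Xu\le2F$. ∎

## 5. A Gibbs measure on grids

Put
$$H=4\varepsilon^{-1}n\log n,\qquad N=n\log^2n,\qquad\theta=\frac{c_1n}{4H}.$$
Here $c_1\in(0,1)$ is chosen so that the exceptional sets of lattices in Lemmas 4 and 6 each have measure at most $e^{-c_1n}$.

For a nonnegative function $\Phi$ on grids, define
$$Z_\Phi(L)=\int_{\mathbb R^n/L}e^{-\Phi(L+t)}dt,\qquad\mathcal E(\Phi)=\frac1\theta\log\int Z_\Phi^\theta\,d\mu_n .$$
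Let $\nu_\Phi$ be the probability measure with $\mu$-density proportional to $Z_\Phi^{\theta-1}e^{-\Phi}$. The functional $\mathcal E$ is decreasing. Jensen's inequality, applied first in $t$ and then in $L$, gives
$$\mathcal E(\Phi')\ge\mathcal E(\Phi)-\mathbb E_{\nu_\Phi}(\Phi'-\Phi).\tag{8}$$

### Nearly symmetric grids

Define
$$\rho(\Lambda)=\min\Big\{n\log n,\ \inf\{n^{-110}|y|:(y,z)\in\Lambda+\Lambda,\ |z|\le3\kappa\}\Big\}.$$
We have $\Lambda+\Lambda=L+2t$, and doubling preserves Haar measure on the torus. So (1) gives, for every $L$,
$$|\{t\in\mathbb R^n/L:\rho(L+t)<n\log n\}|\le n^{-(1/2-2\varepsilon)n}.\tag{9}$$
Put $\Omega_1=5H(1-\rho)_+$ and $\Omega_2=\rho$. Then
$$e^{-\Omega_1}+e^{1-\Omega_2}\ge1.\tag{10}$$

Now fix $\lambda\in\{1,2\}$ and a matrix $\Sigma$ with $J\neq\emptyset$, and write $\Omega=\Omega_\lambda$.

### Choosing the directions of smoothing

Let $\nabla_0=\Sigma^{1/2}\nabla_y$ and
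$$\Gamma(\Lambda)=\frac1N\sum_X\frac{\nabla_0f\,(\nabla_0f)^{\mathsf T}}U .$$
Take a $1/d$-net, in operator norm, of the orthogonal projections of $\mathbb R^d$ of rank $\lfloor d/2\rfloor$. It can be chosen with at most $e^{d^3}$ elements. For $P$ in the net, put
$$\Psi_P=n^{1/4}\big(\|P\Gamma P\|_{\rm op}-4d^{-1}\operatorname{tr}\Gamma\big)_+ .$$

For every grid some $\Psi_P$ vanishes: take $P$ close to the projection onto the lower half of the spectrum of $\Gamma$. Thus $Z_{F+\Omega}\le\sum_PZ_{F+\Omega+\Psi_P}$. Since $s\mapsto s^\theta$ is subadditive, there is a deterministic $P$ such that
$$\Phi:=F+\Omega+\Psi_P\quad\text{satisfies}\quad\mathcal E(\Phi)\ge\mathcal E(F+\Omega)-d^3/\theta.\tag{11}$$
Fix this $P$, and put $\nu=\nu_\Phi$. By (8) and (11), $\mathbb E_\nu\Psi_P\le d^3/\theta$.

Define
$$\nabla=P\Sigma^{1/2}\nabla_y,\qquad\Delta=\nabla\cdot\nabla,\qquad v=\psi''(U-3\eta)\,|\nabla U|^2 .$$
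The function $v$ is supported in $\{4\eta\le U\le5\eta\}$. By (7), $0\le v\lesssim\eta$, and its Euclidean gradient is $\tilde O(n^5U)$. Hence Lemma 4 applies to $v$, and $\int(v-v^-)\le1/n$.

### Good grids

For every $L$,
$$\int\Phi(L+t)\,dt\le V/\varepsilon+n\log n+n\le H.$$
So $e^{-H}\le Z_\Phi\le1$. It follows that $d\nu/d\mu\le e^{H-\Phi}$, that the $L$-marginal of $\nu$ has density at most $e^{\theta H}$, and that the conditional density of $t$ is at most $e^H$.

Call a grid *good* if $\Phi\le2H$, the conclusions of Lemma 6 hold, and the conclusion of Lemma 4 holds for $v$. Then
$$\nu(\text{not good})\le2e^{\theta H-c_1n}+e^{H-n\kappa^{1/6}}+e^{-H}\le3e^{-3c_1n/4}.$$
Take $k=\lfloor\sqrt n\rfloor$. Jensen's inequality, Lemma 5(a) and $|J|\le V/\eta$ give
$$\mathbb E_\nu(\#X)^4\le e^{\theta H}\big(e^H\mathbb E_\mu(\#X)^k\big)^{4/k}\le e^{c_1n/4+o(n)}.$$
By Cauchy–Schwarz,
$$\mathbb E_\nu\big[(1+\#X)^21_{\rm not\ good}\big]\le e^{-cn}.\tag{12}$$

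Every quantity whose expectation we estimate below by restricting to good grids is bounded on all grids by $n^C(1+\#X)^2$. By (12), the other grids contribute a negligible error. We use this without further comment.

On a good grid, Lemma 6 gives
$$\sum_XU<N/2,\qquad\Big\|\sum_XU\zeta\zeta^{\mathsf T}\Big\|_{\rm op}\lesssim\kappa.\tag{13}$$
For vectors or scalars $a_x$ with $|a_x|\lesssim U(x)$, Cauchy–Schwarz in each row then gives
$$\Big\|\sum_Xa_x\zeta^{\mathsf T}\Big\|^2\lesssim\kappa\sum_X\frac{|a_x|^2}{U}\lesssim\kappa\sum_X|a_x|.\tag{14}$$
Also $\operatorname{tr}\Gamma\lesssim1$ on good grids. So the bound on $\mathbb E_\nu\Psi_P$ yields
$$\mathbb E_\nu\|P\Gamma P\|_{\rm op}\lesssim1/d.\tag{15}$$

## 6. The key inequality

**Proposition 7.** $\ \mathbb E_\nu\Lambda(\Delta f)\le\lambda\,\mathbb E_\nu\Lambda(|\nabla f|^2)+\tilde O(n/\kappa)$.

Throughout the proof, $\Lambda\sim\nu$, and $\|\cdot\|_2$ denotes the $L^2$ norm of a random matrix.

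### Step 1. Integration by parts

For $d\times m$ matrices $G$ with $PG=G$, consider the shears
$$S_G(y,z)=(y+\Sigma^{1/2}G\zeta,\ z).$$
They form an abelian group that preserves $\mu$. Let $\mathsf D$ denote the gradient in $G$ at $G=0$. Then
$$M:=\mathsf DF=\sum_X\nabla f\,\zeta^{\mathsf T},\qquad\operatorname{div}M=\sum_X|\zeta|^2\Delta f .$$
By (14), $\|M\|_2\lesssim\sqrt{\kappa n}$.

The functions we differentiate are locally Lipschitz along shear orbits, so their derivatives exist almost everywhere. If such a function and its derivative along a measure-preserving flow are integrable, then that derivative has integral zero, by Fubini's theorem. The moment bounds in Section 5 supply the required integrability.

By (5), $\|\mathsf D\Omega\|\le1$. By (7), $\|\mathsf D\Psi_P\|\lesssim n^{1/4}$ on good grids.

Write $d\nu/d\mu=e^{-\mathcal H}$ and $\bar M=\mathbb E[M\mid L]$. Since $\mathsf D\log Z_\Phi=-\mathbb E[\mathsf D\Phi\mid L]$, we obtain
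$$\|\mathsf D\mathcal H-M+(1-\theta)\bar M\|_2\le n^{1/3}.\tag{16}$$
Integration by parts gives $\mathbb E\operatorname{div}M=\mathbb E\langle M,\mathsf D\mathcal H\rangle$. By (6) and (7), replacing $|\zeta|^2$ by $1$ costs $\tilde O(dn^{2/3})$. Therefore
$$\mathbb E\Lambda(\Delta f)=\|M\|_2^2-(1-\theta)\|\bar M\|_2^2+\tilde O(n/\kappa).\tag{17}$$

It now suffices to construct a $\sigma$-field $\mathcal F_r$, on an extension of the probability space, such that
$$\|\mathbb E[M\mid\mathcal F_r]\|_2^2\le(1-\theta)\|\bar M\|_2^2+\tilde O(n/\kappa),\tag{18}$$
$$\|M\|_2^2\le\lambda\,\mathbb E\Lambda(|\nabla f|^2)+\|\mathbb E[M\mid\mathcal F_r]\|_2^2+\tilde O(n/\kappa).\tag{19}$$
All the norms here are $\lesssim\sqrt{\kappa n}$. So an $L^2$ error of size $\tilde O(\sqrt n\,\kappa^{-3/2})$ changes their squares by $\tilde O(n/\kappa)$, which is allowed.

### Step 2. Sampling points

Put $R=\lfloor n\kappa^{-5}\rfloor$ and $\bar N=\max\{N,2\Lambda(W)\}$. At and near a good grid, $\bar N=N$.

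We define $\xi_1,\dots,\xi_{R+1}\in X\cup\{*\}$ successively. Let $\mathcal F_r=\sigma(\xi_1,\dots,\xi_r)$. Let $\pi_r$ be the orthogonal projection onto the span of the vectors $\zeta(\xi_i)$ with $i\le r$ and $\xi_i\ne*$. Put
$$A_r=\{x\in J:|\pi_r\zeta|\le1/2\}.$$
Given $\Lambda$ and $\mathcal F_r$, let $\xi_{r+1}$ equal each $x\in\Lambda\cap A_r$ with probability $W(x)/\bar N$. With the remaining probability, which is at least $1/2$, let $\xi_{r+1}=*$.

Let $d\omega=W\,dx/N$, a measure of mass at most one. The sampled points are affinely independent. So (A) gives
$$\operatorname{Law}(\xi_1,\dots,\xi_r)\le e^H(\omega+\delta_*)^{\otimes r}.\tag{20}$$
Let $\ell_r$ be the conditional density of $\xi_{r+1}$ given $\mathcal F_r$, with respect to $\omega+\delta_*$. For an $\mathcal F_r$-measurable function $g\ge0$ on $\mathbb R^n$,
$$\int g\,\ell_r\,d\omega=\mathbb E\Big[\bar N^{-1}\sum_{\Lambda\cap A_r}Wg\ \Big|\ \mathcal F_r\Big].\tag{21}$$
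Since $A_{r+1}\subset A_r$, it follows that $\mathbb E[\ell_{r+1}(x)\mid\mathcal F_r]\le\ell_r(x)$ for $\omega$-almost every $x$.

### Step 3. Proof of (18) for every $r\le R$

Let $\tilde\mu$ be the measure on tuples $(\Lambda,\xi_1,\dots,\xi_r)$ given by $\mu$ and counting measure on $(\Lambda\cup\{*\})^r$. It is invariant under shears, and so is the function $\pi_r$.

Fix $G_0=PG_0$ and put $G=G_0(1-\pi_r)$. The flow $s\mapsto S_{sG}$ fixes each sampled point. It also preserves $\tilde\mu$. Indeed, let $\chi$ be a probability density on the shear group, and let $g\ge0$. Since $G$ is constant on shear orbits,
$$\int g\circ S_{sG}\,d\tilde\mu=\iint(g\circ S_{G'})\,\chi(G'-sG)\,d\tilde\mu\,dG'=\iint g\,\chi(G'-sG)\,d\tilde\mu\,dG'=\int g\,d\tilde\mu .$$

The joint law of $(\Lambda,\xi_1,\dots,\xi_r)$ has $\tilde\mu$-density $e^{-\mathcal H}\prod_{i\le r}p_i$, where $p_i$ is the probability of the $i$th choice. Multiply this density by a bounded function of the sample, differentiate along the flow, and integrate. Since $G_0$ is arbitrary, we get
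$$\mathbb E\Big[\Big(\mathsf D\mathcal H-\sum_{i\le r}\mathsf D\log p_i\Big)(1-\pi_r)\ \Big|\ \mathcal F_r\Big]=0 .$$

Consider a good grid. If $\xi_i\ne*$, then $p_i=W(\xi_i)/N$ has derivative zero along these flows. If $\xi_i=*$, then $p_i=1-N^{-1}\sum_{\Lambda\cap A_{i-1}}W\ge1/2$. The condition $|\pi_{i-1}\zeta|\le1/2$ is shear invariant, so (14) gives $\|\mathsf D\log p_i\|\lesssim\sqrt{\kappa/n}$. Together with (16), this shows that
$$\|\mathbb E[M\mid\mathcal F_r](1-\pi_r)\|_2\le(1-\theta)\|\bar M\|_2+\tilde O\big(n^{1/3}+R\sqrt{\kappa/n}\big).\tag{22}$$

It remains to bound $M\pi_r$. For $x\in A_i$ we have $|(1-\pi_i)\zeta|^2\ge1/2$. So Gram–Schmidt orthogonalization and (13) give, on a good grid,
$$\mathbb E\big[\|M(\pi_{i+1}-\pi_i)\|^2\mid\Lambda,\mathcal F_i\big]\le\frac2N\sum_XW\,|M(1-\pi_i)\zeta|^2\lesssim\frac\kappa n\|M\|^2 .$$
Summing over $i<r$ yields $\|M\pi_r\|_2^2\lesssim R\kappa^2\le n\kappa^{-3}$. With (22), this proves (18).

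### Step 4. Choosing $r$

Put $T=\exp(\kappa^9)$ and
$$\alpha_r=\Pr(\ell_r(\xi_{r+1})>T),\qquad\beta_r=\mathbb E\int_{\{\ell_r\le T\}}\big(\sqrt{\ell_{r+1}}-\sqrt{\ell_r}\big)^2d\omega .$$

By (20), $\prod_{r<R}\ell_r(\xi_{r+1})\le e^H$ almost surely. The negative part of each $\log\ell_r(\xi_{r+1})$ has expectation at most $2/e$. Hence
$$\sum_{r<R}\alpha_r\le(H+R)/\log T .$$

Next, let $\phi(s)=s\log(1+T/s)$. This function is nonnegative, increasing and concave. Moreover $-\phi''(s)=T^2/(s(s+T)^2)\ge1/(9s)$ for $s\le2T$. For $0<a\le T$ and $b\ge0$, we claim that
$$\phi(a)+\phi'(a)(b-a)-\phi(b)\ge\tfrac1{100}(\sqrt b-\sqrt a)^2 .$$
If $b\le2T$, the left side is at least $\frac19(b\log(b/a)-b+a)\ge\frac19(\sqrt b-\sqrt a)^2$. If $b>2T$, it is at least $\int_T^{3T/2}\frac{b-s}{9s}\,ds\ge b/100$. This proves the claim.

Apply it with $a=\ell_r(x)$ and $b=\ell_{r+1}(x)$, and use the supermartingale property from Step 2. That property also forces $b=0$ when $a=0$. We obtain
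$$\beta_r\le100\,\mathbb E\int\big(\phi(\ell_r)-\phi(\ell_{r+1})\big)\,d\omega .$$
By telescoping and Jensen's inequality, $\sum_{r<R}\beta_r\le100\log(1+T)$.

We may therefore fix $r<R$ such that
$$\alpha_r\lesssim\kappa^{-4},\qquad\beta_r\lesssim\kappa^{14}/n.\tag{23}$$

### Step 5. Proof of (19)

Define the $\mathcal F_r$-measurable set $\mathcal R$ and the matrix $M'$ by
$$\mathcal R=\{x\in J:|\pi_r\zeta|\le1/4,\ \ell_r(x)\le T\},\qquad M'=\sum_{\Lambda\cap\mathcal R}\nabla f\,\zeta^{\mathsf T}.$$
By (13), (21) and (23),
$$\mathbb E\sum_{X\setminus\mathcal R}W\lesssim\kappa R+N\alpha_r\lesssim n\kappa^{-4}.$$
Since $|\nabla f|\lesssim W$, (14) gives $\|M-M'\|_2^2\lesssim n\kappa^{-3}$. So it suffices to prove (19) with $M'$ in place of $M$.

Put $b=\nabla f/W$, with $b=0$ off the support of $f$. Then $|b|\lesssim1$. For $x,x'\in\mathcal R$, let
$$h(x,x')=\langle b(x),b(x')\rangle\,\langle\zeta,\zeta'\rangle\,1\{|\langle\zeta,\zeta'\rangle|\le\kappa^{-15}\}.$$
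Let $h=0$ for all other arguments, including $*$. Then $\|M'\|^2$ equals $\sum_{x,x'\in X}W(x)W(x')h(x,x')$ plus the diagonal terms and the terms from linked pairs.

*Diagonal terms and linked pairs.* Work on a good grid. The diagonal contributes at most $\Lambda(|\nabla f|^2)+\tilde O(n^{2/3})$. The exceptional pairs in Lemma 6(b) contribute $\tilde O(\kappa^{70})$.

The other linked pairs have a common sum $(y_0,z_0)$, so they form a matching. Their contribution is at most $1+O(n^{-1/3})$ times the sum of $|\nabla f|^2$ over the matched points. This bound suffices when $\lambda=2$.

When $\lambda=1$, fewer than $n/\kappa$ points are matched. Suppose otherwise, and take $k$ of them, forming complete pairs, with $n/\kappa\le k\le n$. Lemma 6(a) gives
$$\frac{k|z_0|}{2\sqrt m}=\Big|\sum\zeta\Big|\le\sqrt{2k\kappa},$$
so $|z_0|\le3\kappa$. Since $|y_0|\le2n^{103}$, we get $\rho\le1/2$ and hence $\Omega_1>2H$. This contradicts goodness.

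In both cases,
$$\|M'\|_2^2\le\lambda\,\mathbb E\Lambda(|\nabla f|^2)+\mathbb E\sum_{x,x'\in X}W(x)W(x')h(x,x')+\tilde O(n/\kappa).\tag{24}$$

*Expressing the remaining sum through the sample.* Suppose that $\xi_{r+1}=x$ and $h(x,x')\ne0$. Then
$$|\pi_{r+1}\zeta'|\le\frac14+\frac{\kappa^{-15}+1/16}{0.9}<\frac12,$$
so $x'\in A_{r+1}$. Hence the expectation of the double sum in (24) equals $N^2\,\mathbb Eh(\xi_{r+1},\xi_{r+2})$, up to a negligible error.

*Independent samples.* Let $\xi,\xi'$ be conditionally independent given $\mathcal F_r$, each with density $\ell_r$. On $\mathcal R^2$ their conditional law is at most $T^2\omega\otimes\omega$. By (6),
$$(\omega\otimes\omega)\{\langle\zeta,\zeta'\rangle^2>\kappa^9(\log n)^8/n\}\le T^{-3}.\tag{25}$$
So removing the indicator from $h$ changes $\mathbb Eh(\xi,\xi')$ by $\tilde O(1/T)$. By (21),
$$N^2\,\mathbb Eh(\xi,\xi')=\|\mathbb E[M'\mid\mathcal F_r]\|_2^2+O(1).\tag{26}$$

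The matrix $\Gamma_r=\int bb^{\mathsf T}\ell_r\,d\omega$ has trace $\lesssim1$. By (21), it satisfies $\Gamma_r\preceq2\,\mathbb E[P\Gamma P\mid\mathcal F_r]$. Therefore (25) and (15) give
$$\mathbb Eh(\xi,\xi')^2\lesssim\frac{\kappa^9}n\,\mathbb E\|\Gamma_r\|^2+\frac1T\lesssim\frac{\kappa^9}{nd}=\frac{\kappa^{-16}}n.\tag{27}$$

*Comparison.* We have
$$\mathbb Eh(\xi_{r+1},\xi_{r+2})-\mathbb Eh(\xi,\xi')=\mathbb E\int h(\xi_{r+1},x)\,\big(\ell_{r+1}(x)-\ell_r(x)\big)\,d\omega(x).$$
Write
$$\ell_{r+1}-\ell_r=2\sqrt{\ell_r}\big(\sqrt{\ell_{r+1}}-\sqrt{\ell_r}\big)+\big(\sqrt{\ell_{r+1}}-\sqrt{\ell_r}\big)^2.$$
By Cauchy–Schwarz, (23) and (27), the difference has absolute value at most
$$2\sqrt{\beta_r\,\mathbb Eh(\xi,\xi')^2}+\|h\|_\infty\beta_r\lesssim\sqrt{\frac{\kappa^{14}}n\cdot\frac{\kappa^{-16}}n}+\kappa^{-15}\frac{\kappa^{14}}n\lesssim\frac1{n\kappa}.$$
After multiplication by $N^2$, this is $\tilde O(n/\kappa)$. With (24) and (26), this proves (19), and hence Proposition 7. ∎

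## 7. Proof of Theorem 3

For fixed $\lambda$, define
$$\mathcal G(\Sigma)=\mathcal E(F+\Omega_\lambda)+\frac{1-\varepsilon}\lambda\int u,$$
where $F$ and $u$ are formed from $\Sigma$.

**One step.** Suppose $J\neq\emptyset$, and take $P$ and $\nu$ from Section 5. Put $s_0=d^{-3}$ and
$$\Sigma_s=\Sigma+2s\,\Sigma^{1/2}P\Sigma^{1/2}\qquad(0\le s\le s_0).$$
We claim that
$$\mathcal G(\Sigma_{s_0})\ge\mathcal G(\Sigma)-\tilde O(s_0n/\kappa).\tag{28}$$

The corresponding functions satisfy $\partial_sU_s=\Delta U_s$. At $s=0$, the chain rule gives
$$\partial_su=\Delta u-v,\qquad\partial_sf=\Delta f-\lambda|\nabla f|^2-\frac v{\lambda(1-u)}.$$

By (7) and the remark after it, $|\partial_s\log U_s|\lesssim d$ wherever $U_s\ge\eta$. So if $U_s(x)\ge4\eta$ for some $s\le s_0$, then $x\in J$ and $U_s(x)=(1+o(1))U(x)$ throughout the interval. It follows that
$$|\partial_s^2u_s|+|\partial_s^2f_s|\lesssim d^2U1_J .$$

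By the definition of a good grid, $\mathbb E_\nu\Lambda(v)\ge(1-\varepsilon)\int v-1$. Taylor's formula and Proposition 7 now give
$$\mathbb E_\nu(F_{s_0}-F)\le-s_0\frac{1-\varepsilon}\lambda\int v+\tilde O(s_0n/\kappa),$$
$$\int u_{s_0}-\int u=-s_0\int v+\tilde O(s_0n/\kappa).$$
On the other hand, monotonicity of $\mathcal E$, (8) and (11) give
$$\mathcal E(F_{s_0}+\Omega)\ge\mathcal E(F_{s_0}+\Omega+\Psi_P)\ge\mathcal E(F+\Omega)-d^3/\theta-\mathbb E_\nu(F_{s_0}-F).$$
The terms involving $\int v$ cancel in $\mathcal G$, and $d^3/\theta\le s_0n/\kappa$. This proves (28).

**Iteration.** Start from $\Sigma=n^{-8}\mathrm{Id}$ and repeat the step while $J\ne\emptyset$. Each step multiplies $\det\Sigma$ by $(1+2s_0)^{\lfloor d/2\rfloor}$. By (5), the process stops after $O(s_0^{-1}\log n)$ steps. The total error is $\tilde O(n/\kappa)=o(n)$. At the end $u=0$, so $\mathcal G=\mathcal E(\Omega_\lambda)$.

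For the initial matrix we have $J\subset K_1:=(1+2n^{-3})K$, and
$$\int u\ge\int_{K_1}(U-5\eta)\ge(1-2\varepsilon)V.$$
Writing $F^{(\lambda)}$ for the initial $F$, we conclude that
$$\mathcal E(F^{(\lambda)}+\Omega_\lambda)\le\mathcal E(\Omega_\lambda)-(1-4\varepsilon)V/\lambda .$$
Here $\mathcal E(\Omega_1)\le0$, and (9) gives $\mathcal E(\Omega_2)\le1-(\frac12-2\varepsilon)n\log n$.

**Conclusion.** Put $Z_\lambda=Z_{F^{(\lambda)}+\Omega_\lambda}$. By Markov's inequality,
$$\log Z_\lambda(L)\le\mathcal E(F^{(\lambda)}+\Omega_\lambda)+\varepsilon n\log n\qquad(\lambda=1,2),$$
except with probability at most $2e^{-\theta\varepsilon n\log n}\le e^{-cn}$.

A grid that misses $K_1$ has $F^{(1)}=F^{(2)}=0$. So, outside this exceptional event, (10) gives
$$\operatorname{unc}(K_1,L)\le Z_1+eZ_2\le\exp\Big(-\min\Big\{V,\frac{V+n\log n}2\Big\}+10\varepsilon n\log n\Big).$$
Apply this with $K_1$ equal to the body in Theorem 3. Since $|K_1|=V+o(1)$, taking $\varepsilon<\delta/11$ proves the theorem. ∎

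## 8. Proof of Theorem 1

We show that a single uncovered point forces an uncovered density of about $e^{-I(K)}$ for a slightly smaller body. For balls, the gain from this kind of perturbation is related to the arguments in [Du, BGLPS].

We may assume $\delta\le1$. Dilate $K$ to have volume $V=I(K)+\delta n\log n$, and adopt the conventions of Section 2.

**The perturbation.** Let $D$ be the set of vectors $h$ with
$$\frac1{2\operatorname{Leb}(K)}\int_{\partial K}|\langle h,\mathbf n\rangle|\le\frac1{\log^3n}.$$
By affine invariance, $|D|=Ve^{-I(K)}(\log n)^{-3n}$. Also $D\subset K-K$, because $\operatorname{Leb}(K)$ is at most the area of the projection of $K$ along $h$ times the length of its longest chord parallel to $h$.

Let $h$ be uniform in $D$. Let $D_1$ be the symmetric convex body with support function $\sigma(e)=\mathbb E|\langle h,e\rangle|$. By Fubini's theorem,
$$\frac1{\operatorname{Leb}(K)}\int_{\partial K}\sigma(\mathbf n)\le\frac2{\log^3n}.\tag{29}$$
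The left side is the right derivative at zero of $s\mapsto\log|K+sD_1|$. This function is concave by the Brunn–Minkowski inequality. Hence
$$|K+sD_1|\le V\exp(2s/\log^3n)\qquad(s\ge0).\tag{30}$$

**The smaller body.** Put $s_1=\log^2n$ and $K'=\{x:x+s_1D_1\subset K\}$. We use the standard bound
$$\operatorname{Leb}(K\setminus K')\le s_1\int_{\partial K}\sigma(\mathbf n).$$
For a polytope it holds because $K\setminus K'$ is covered by prisms of height $s_1\sigma(\mathbf n)$ over the facets. The general case follows by approximation from inside. By (29), $|K'|\ge(1-2/\log n)V$.

Let $s(x)=\min\{s\ge0:x\in K+sD_1\}$. For $x\notin K$, take an outer normal $e$ of $K+s(x)D_1$ at $x$. If $x+h\in K'$, then $-\langle h,e\rangle\ge(s_1+s(x))\sigma(e)$. Borell's exponential tail bound for log-concave variables gives
$$\Pr(x+h\in K')\le Ce^{-c(s_1+s(x))}\qquad(x\notin K).$$
The probability is zero if $|x|>3(n+1)$.

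Define $v(x)$, for all $x$, as the right side multiplied by a continuous $[0,1]$-valued cutoff that equals one on $3(n+1)B$ and is supported in $Q$. Then $v\le n^{-90}$. Since $B\subset K$, (30) gives
$$\int v^+\le Ce^{-cs_1}\int_0^\infty e^{-cs}\,\big|(1+n^{-11})(K+sD_1)\big|\,ds\le\frac1n .$$

**Conclusion.** With probability at least $1-e^{-cn}$, where now $c=c(\delta)$, the following all hold.

1. Every translate $\Lambda$ of $L$ has $\Lambda(v)\le3/n$. This follows from Lemma 4.
2. $D$ injects into $\mathbb R^n/L$. This follows from (A), since $|2D|\le e^{-n}$.
3. $\operatorname{unc}(K',L)\le\exp(-I(K)-\frac\delta5n\log n)$. This follows from Theorem 3 with $\delta/4$, since $I(K)\le n\log n$.

Suppose that such a lattice has $L+K\ne\mathbb R^n$. Then some translate $\Lambda$ misses $K$. By property 1, $\Lambda+h$ misses $K'$ with probability at least $1/2$. By property 2,
$$\operatorname{unc}(K',L)\ge|D|/2\ge\exp\big(-I(K)-3n\log\log n\big).$$
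For large $n$ this contradicts property 3. Hence $L+K=\mathbb R^n$, and $\Theta_K(L)\le V$. ∎

## References

[BGLPS] B. Bukh, J. Gao, X. Liu, O. Pikhurko, S. Sun, *Covering large-dimensional Euclidean spaces by random translates of a given convex body*, arXiv:2510.25685.

[BLL] H. J. Brascamp, E. H. Lieb, J. M. Luttinger, *A general rearrangement inequality for multiple integrals*, J. Funct. Anal. 17 (1974).

[CFR] H. S. M. Coxeter, L. Few, C. A. Rogers, *Covering space with equal spheres*, Mathematika 6 (1959).

[DD] M. Dhar, Z. Dvir, *Linear hashing with $\ell_\infty$ guarantees and two-sided Kakeya bounds*, FOCS 2022.

[Du] I. Dumer, *Covering spheres with spheres*, Discrete Comput. Geom. 38 (2007).

[Ed] J. Edmonds, *Minimum partition of a matroid into independent subsets*, J. Res. Nat. Bur. Standards 69B (1965).

[EL] R. Eldan, J. Lehec, *Bounding the norm of a log-concave vector via thin-shell estimates*, Geometric Aspects of Functional Analysis (2014); arXiv:1306.3696.

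[K1] B. Klartag, *Logarithmic bounds for isoperimetry and slices of convex sets*, Ars Inveniendi Analytica (2023).

[K2] B. Klartag, *Poisson approximation of random lattices*, arXiv:2605.10479.

[KLS] R. Kannan, L. Lovász, M. Simonovits, *Isoperimetric problems for convex bodies and a localization lemma*, Discrete Comput. Geom. 13 (1995).

[KLSS] S. Kopparty, V. Lev, S. Saraf, M. Sudan, *Kakeya-type sets in finite vector spaces*, J. Algebraic Combin. 34 (2011).

[LL] H. Li, X. Liu, *Nearly sharp bounds for lattice coverings by convex bodies*, arXiv:2607.28429.

[Lu] B. Lund, *Two-sided linear hashing and quadratic density bounds for smooth lattice coverings*, arXiv:2609.20351.

[M] A. Montanari, *Estimating random variables from random sparse observations*, European Trans. Telecommun. 19 (2008).

[O1] OpenAI, *A single-lattice covering bound of order $n\log n$*, preprint, September 2026, github.com/openai/math.

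[O2] OpenAI, *Translative covering densities of order $n\log n$*, preprint, September 2026, github.com/openai/math.

[ORW] O. Ordentlich, O. Regev, B. Weiss, *New bounds on the density of lattice coverings*, J. Amer. Math. Soc. 35 (2022), 295–308; arXiv:2006.00340.

[ORW2] O. Ordentlich, O. Regev, B. Weiss, *Bounds on the density of smooth lattice coverings*, arXiv:2311.04644.

[R1] C. A. Rogers, *A note on coverings*, Mathematika 4 (1957).

[R2] C. A. Rogers, *Mean values over the space of lattices*, Acta Math. 94 (1955).

[RT] P. Raghavendra, N. Tan, *Approximating CSPs with global cardinality constraints using SDP hierarchies*, SODA 2012.

[S] R. Schneider, *Convex Bodies: The Brunn–Minkowski Theory*, 2nd ed., Cambridge University Press, 2014.
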